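\documentclass[a4paper,11pt]{amsart}
\usepackage[text={400pt,660pt},centering]{geometry}
\usepackage{amsthm,amssymb,amsmath}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ab}{\overline{\mathbf{a}}}
\newcommand{\bs}{\boldsymbol{\sigma}}
\newcommand{\ep}{\varepsilon}
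\newcommand{\id}{\mathsf{Id}}
\renewcommand{\d}{\mathrm{d}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Lip}{Lip}

\title[Fluctuations without detailed balance]{Hydrodynamics and fluctuations for interacting particle systems without detailed balance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study random walks on $\Z^d$ whose jump rates depend on the nearby particles. The rates satisfy the gradient condition and lie within a small but fixed distance of those of independent walks. They are otherwise arbitrary, so the dynamics is in general neither reversible nor attractive, and no invariant measure is known. In every dimension, we classify the translation-invariant stationary states, derive the nonlinear hydrodynamic equation, and prove central limit theorems for the density field, both in the stationary states and along time-dependent profiles. For $d \ge 2$, this establishes for these models the long-range correlations predicted in 1990 for anisotropic conservative dynamics without detailed balance.
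\end{abstract}
\maketitle

\section{Introduction}

This paper is about a cloud of identical particles hopping on $\Z^d$, $d\ge1$, at rates that depend on their surroundings. A configuration is an element $\eta$ of $\N^{\Z^d}$, with $\N=\{0,1,\dots\}$. We write $\delta_z$ for the configuration with one particle at $z$, and $\tau_x\eta:=\eta(x+\cdot)$. For a function $F$ of the configuration and a unit vector $e\in\{\pm e_1,\dots,\pm e_d\}$, we set
\[
D_zF(\eta):=F(\eta+\delta_z)-F(\eta),\qquad \pi_{x,e}F(\eta):=F(\eta-\delta_x+\delta_{x+e})-F(\eta),
\]
with $\pi_{x,e}F(\eta):=0$ if $\eta(x)=0$. The dynamics $(\eta_t)_{t\ge0}$ has generator
\begin{equation}\label{e.gen}
\cL F:=\sum_{x,e}c_{x,e}\,\pi_{x,e}F,\qquad c_{x,e}:=c_e\circ\tau_x,
\end{equation}
and semigroup $(P_t)_{t\ge0}$. The rates $c_e\ge0$ are subject to three conditions, which involve parameters $R\ge1$ and $\ep\in[0,\frac12]$.
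\begin{itemize}
\item \emph{Finite range}: $c_e$ only depends on $(\eta(z))_{|z|\le R}$, and vanishes if $\eta(0)=0$.
\item \emph{Gradient condition}: for some matrix-valued function $h$ of $(\eta(z))_{|z|\le R}$, vanishing at the empty configuration, and for every $i$,
\begin{equation}\label{e.grad}
c_{0,e_i}-c_{e_i,-e_i}=\sum_{j=1}^d\big(h_{ij}-h_{ij}\circ\tau_{e_j}\big).
\end{equation}
\item \emph{Small contrast}: with $\tilde c_e:=c_e-\eta(0)$ and $\tilde h:=h-\eta(0)\id$, we have
\begin{equation}\label{e.small}
|D_z\tilde c_e(\eta)|\le\ep\quad\text{and}\quad|D_z\tilde h_{ij}(\eta)|\le\ep\qquad\text{for all }\eta,z,e,i,j.
\end{equation}
\end{itemize}
The main example is
\begin{equation}\label{e.example}
c_{e_i}=c_{-e_i}=\eta(0)+\ep\, b_i(\eta),\qquad h=\operatorname{diag}(c_{e_1},\dots,c_{e_d}),
\end{equation}
where the $b_i$ are any functions of range $R$ that vanish when $\eta(0)=0$ and satisfy $|D_zb_i|\le1$. Each particle then performs a driftless walk whose diffusivity depends on the particles around it.

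Gu, Mourrat and Nitzschner \cite{GMN} studied the equilibrium fluctuations of particles with such a diffusivity in continuous space. Their generator is in divergence form, which makes the Poisson measures reversible. The model \eqref{e.example} is the lattice counterpart in non-divergence form. It has in general no detailed balance, no explicit invariant measure and no monotone coupling, so it is out of equilibrium even when it is stationary. Our aim is to obtain the hydrodynamic limit and the fluctuation theory without these structures.

We fix $\beta\in(0,\frac d2)$ and set $p:=2d+2$. \emph{There exists $\ep_0(d,R,\beta)>0$ such that all the results below hold whenever $\ep\le\ep_0$.} The parameter $\ep$ stays fixed in every scaling limit.

A function $V$ is \emph{Lipschitz} if $|V(\eta)-V(\eta')|\le\sum_z\alpha_z|\eta(z)-\eta'(z)|$ for some summable family $\alpha_z\ge0$, and $\Lip(V)$ is the infimum of $\sum_z\alpha_z$. It is \emph{local} if it depends on finitely many sites. We let $\cS$ be the set of translation-invariant probability measures $\nu$ that are stationary for the dynamics and satisfy $\nu(\eta(0)^2)<\infty$. The word ``ergodic'' always refers to translations. On the torus $\T_L:=(\Z/L\Z)^d$, the dynamics with $n$ particles is a finite irreducible Markov chain, whose invariant law we denote by $\nu_{L,n}$.

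\begin{theorem}[Stationary states]\label{t.states}
For every $\rho\ge0$, the set $\cS$ contains exactly one ergodic measure $\nu_\rho$ with $\nu_\rho(\eta(0))=\rho$. Every element of $\cS$ is a mixture of these measures, and $\nu_{L,n}$ converges locally to $\nu_\rho$ when $L\to\infty$ and $nL^{-d}\to\rho$. For every local Lipschitz function $V$, the mapping $\Phi_V:\rho\mapsto\nu_\rho(V)$ is continuously differentiable, and there exists $C(d,R,\beta,\rho,V)<\infty$ such that for every $t\ge0$,
\begin{equation}\label{e.relax}
\Var_{\nu_\rho}(P_tV)\le C(1+t)^{-\beta}.
\end{equation}
\end{theorem}

For independent particles, the optimal exponent in \eqref{e.relax} is $\frac d2$. Theorem~\ref{t.states} allows us to define the bulk diffusion matrix and the mobility,
\[
\ab(\rho):=\tfrac12\big(\Phi_h'(\rho)+\Phi_h'(\rho)^{\mathsf T}\big),\qquad \bs(\rho):=\tfrac12\operatorname{diag}\big(\nu_\rho(c_{e_i}+c_{-e_i})\big)_{1\le i\le d}.
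\]
We will see that $|\ab(\rho)-\id|\le\frac12$. Here and below, matrices carry the Frobenius norm, with scalar product denoted by a colon. The object of interest is the fluctuation field
\begin{equation}\label{e.Y}
Y^N_t(f):=N^{-\frac d2}\sum_xf(x/N)\big(\eta_{N^2t}(x)-\E[\eta_{N^2t}(x)]\big).
\end{equation}
We say that $Y^N$ \emph{converges} to $Y$ if every finite family $(Y^N_{t_j}(f_j))_j$, with $f_j$ smooth and compactly supported, converges to $(Y_{t_j}(f_j))_j$ in law, together with its covariances.

\begin{theorem}[Stationary fluctuations]\label{t.stat}
Let the process on $\Z^d$ start from $\nu_\rho$. Then $Y^N$ converges to the centered Gaussian field with covariance
\begin{equation}\label{e.cov.stat}
\E[Y_t(f)Y_s(g)]=\int_{\R^d}\frac{k\cdot\bs(\rho)k}{k\cdot\ab(\rho)k}\,e^{-|t-s|\,k\cdot\ab(\rho)k}\,\hat f(k)\overline{\hat g(k)}\,\frac{\d k}{(2\pi)^d}.
\end{equation}
\end{theorem}

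This field is a stationary solution of $\partial_tY=\nabla\cdot\ab\nabla Y+\nabla\cdot(\sqrt{2\bs}\,\xi)$, where $\xi$ is a vector-valued space-time white noise. In reversible models such as that of \cite{GMN}, the Einstein relation makes $\bs$ a multiple of $\ab$, and $Y_0$ is a white noise. Here the relation typically fails.

\begin{corollary}[Long-range correlations]\label{c.long}
Let $d\ge2$ and $\rho>0$.
\begin{enumerate}
\item Suppose that $\bs(\rho)$ is not a multiple of $\ab(\rho)$. Then, away from the origin, the covariance kernel of $Y_0$ is a nonzero homogeneous function of degree $-d$. Moreover, $\sum_x|\Cov_{\nu_\rho}(\eta(0),\eta(x))|=\infty$.
\item In the model \eqref{e.example}, let $B_i(\rho)$ be the mean of $b_i$ under the product Poisson measure of density $\rho$. If $B_i(\rho)-\rho B_i'(\rho)$ is not the same for all $i$, then the hypothesis of (1) holds for every sufficiently small $\ep>0$.
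\end{enumerate}
\end{corollary}

For instance, the choice $b_1=\mathbf 1_{\{\eta(0)\ge1,\ \eta(e_1)=0\}}$ and $b_2=\dots=b_d=0$ gives a model that is not attractive. It satisfies the condition in (2) at every density, since $B_1(\rho)/\rho=\int_1^2e^{-s\rho}\,\d s$ has a negative derivative.

The last result concerns profiles that evolve in time. We write $\T:=(\R/\Z)^d$, and use $\partial f$ and $\partial^2f$ for the spatial gradient and Hessian of a function of a continuous variable.

\begin{theorem}[Hydrodynamic limit and non-equilibrium fluctuations]\label{t.noneq}
Let the process on $\T_N$ start from a deterministic configuration $\eta_0$. Assume that $N^{-d}\sum_x\eta_0(x)^p$ is bounded in $N$, and that $N^{-d}\sum_x\eta_0(x)\delta_{x/N}$ converges weakly to $u_0(x)\,\d x$.
\begin{enumerate}
\item For every $t\ge0$, the measure $N^{-d}\sum_x\eta_{N^2t}(x)\delta_{x/N}$ converges weakly, in probability, to $u(t,\cdot)$. Here $u$ is the unique nonnegative distributional solution in $L^2_{\mathrm{loc}}([0,\infty)\times\T)$, taken weakly continuous in time, of
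\begin{equation}\label{e.pde}
\partial_tu=\sum_{i,j}\partial_i\partial_j\Phi_{h_{ij}}(u),\qquad u(0,\cdot)=u_0.
\end{equation}
\item The field $Y^N$ converges to the centered Gaussian field with covariance
\begin{equation}\label{e.cov}
\E[Y_t(f)Y_s(g)]=2\int_0^{t\wedge s}\!\!\int\partial\varphi^{t,f}\cdot\bs(u)\,\partial\varphi^{s,g},
\end{equation}
where $\varphi=\varphi^{t,f}$ is the unique solution in $L^2([0,t];H^2)\cap H^1([0,t];L^2)$ of
\begin{equation}\label{e.back}
\partial_s\varphi+\ab(u):\partial^2\varphi=0,\qquad\varphi(t,\cdot)=f.
\end{equation}
\end{enumerate}
\end{theorem}

The proofs rest on one observation. If $U$ solves the backward equation of the process, then $g(z,\eta):=D_zU(\eta)$ solves a closed linear equation, which is parabolic and in non-divergence form in the variable $z$. This equation has no maximum principle. However, $\sum_z|\nabla g(z,\eta)|^2$ satisfies a differential inequality \emph{at every configuration $\eta$}, which can therefore be integrated against a measure about which nothing is known. Identity \eqref{e.key} below is what makes the inequality close.

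The gradient condition and the smallness of $\ep$ are both used in an essential way, and we do not treat non-gradient models without detailed balance. The fields in \eqref{e.Y} are centered by their exact means. We prove neither tightness in path space nor a rate in the central limit theorems.

\subsection*{Related works}
The entropy methods \cite{GPV,Yau} and the classical theory of equilibrium fluctuations \cite{BR} start from an explicit family of invariant measures; see \cite{KL,Spohn}. The same is true of the quantitative theory of non-gradient models \cite{GGM,GMN,FGW}, and of the relaxation estimates in \cite{JLQY,GY}. Non-equilibrium fluctuations were obtained in \cite{CY} for $d=1$, and in \cite{JM,LS} for exclusion processes with $d\le3$, through entropy estimates with respect to explicit reference measures.

When invariant measures are not explicit, earlier results use some other structure, such as closed equations for the correlation functions. Attractiveness yields Euler limits in one dimension \cite{BGRS}. For continuous fields with additive noise, two solutions driven by the same noise may contract. This idea comes from \cite{FS}, and is used for nonlinear parabolic equations in \cite{CDS}. Our Section~\ref{s.hydro} follows the general plan of \cite{FS}, with the estimate on $DU$ replacing that coupling. A renormalization approach to diffusion in coupled maps is developed in \cite{BK}. To our knowledge, Theorems~\ref{t.states}, \ref{t.stat} and \ref{t.noneq} are the first results of their kind for a class of particle systems with nonlinear hydrodynamics that have neither explicit invariant measures nor attractiveness.

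The structure factor in \eqref{e.cov.stat} and the resulting power-law correlations were predicted by Garrido, Lebowitz, Maes and Spohn \cite{GLMS}, and by Grinstein, Lee and Sachdev \cite{GLS}. A perturbative expansion for anisotropic zero-range processes appears in \cite{MR}.

Differentiating a dynamics and homogenizing the linearized equation is the method of \cite{NS,GOS} for gradient fields; see \cite{BG} for conservative dynamics. Discrete Bochner identities were used for reversible particle systems in \cite{BCDP}. Testing a non-divergence equation against the Laplacian of its solution goes back to the work of Bernstein and Cordes \cite{Cordes}.

\subsection*{Organization of the paper}
Section~\ref{s.prelim} sets up the notation and gives locality and moment bounds. Section~\ref{s.energy} contains the main energy estimate and its consequences for variances. In Section~\ref{s.hydro}, we construct the stationary states and prove the hydrodynamic limit. Section~\ref{s.homog} homogenizes the linearized dynamics and completes the proof of Theorem~\ref{t.states}. The results on fluctuations are proved in Section~\ref{s.fluct}.

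\section{Preliminaries}\label{s.prelim}

Constants $C$ depend on $d$, $R$ and $\beta$, and on other parameters when these are shown as subscripts or announced. They never depend on $L$ or $\ep$. We decrease $\ep_0$ finitely many times.

\subsection{The lattice}
We work on $\T_L$ with $L>10dR$, and write $|z|$ for the distance to the origin. The scalar product $\langle\cdot,\cdot\rangle$ and the norms $\|\cdot\|_q$ refer to the counting measure, and $\|\cdot\|:=\|\cdot\|_2$. For $y:\T_L\to\R$, we set
\[
\nabla_iy(x):=y(x+e_i)-y(x),\quad\nabla^2_{ij}y(x):=\nabla_iy(x)-\nabla_iy(x-e_j),\quad\Delta:=\sum_i\nabla^2_{ii}.
\]
Plancherel's identity gives
\begin{equation}\label{e.planch}
\|\nabla^2y\|=\|\Delta y\|\ge4L^{-1}\|\nabla y\|.
\end{equation}
For an integer $1\le\ell<L/2$, we let $y^\ell(x)$ be the average of $y$ over $x+\{-\ell,\dots,\ell\}^d$, so that $\|y-y^\ell\|\le C\ell\|\nabla y\|$.

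We use three classical facts. For $1\le r\le L$, the kernel $\mathsf k_t$ of $e^{t\Delta}$ satisfies
\begin{equation}\label{e.hk}
\mathsf k_{r^2}(z)+r|\nabla\mathsf k_{r^2}(z)|\le Cr^{-d}e^{-|z|/r}.
\end{equation}
Since $p\ge d$, the Gagliardo--Nirenberg inequality on cubes of side comparable to $r$ gives
\begin{equation}\label{e.gn}
\|y\|_{2p/(p-1)}^2\le Cr^{-d/p}\,\|y\|\,\big(\|y\|+r\|\nabla y\|\big).
\end{equation}
Finally, for a time-dependent matrix field $H$, let $(\cT H)_t:=\int_0^te^{(t-s)\Delta}(\nabla^2)^*H_s\,\d s$. For $q\in(1,\infty)$, uniformly in $L$ and $T$, we have the parabolic Calder\'on--Zygmund estimate
\begin{equation}\label{e.cz}
\int_0^T\|(\cT H)_t\|_q^q\,\d t\le C_q\int_0^T\|H_t\|_q^q\,\d t,\qquad\text{with }C_2=1.
\end{equation}
This follows from Plancherel's identity for $q=2$, and from the Marcinkiewicz multiplier theorem and transference in general; see \cite{Gra}.

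For $r\ge1$, we will use the weight
\[
w_r(z):=\Big(1+r^{-2}\sum_iL^2\sin^2(\pi z_i/L)\Big)^d.
\]
It is comparable to $(1+|z|/r)^{2d}$, so $\sum_zw_r(z)^{-2}\le Cr^d$. It decreases with $r$, and both $w=w_r$ and $w=1/w_r$ satisfy $r|\nabla w|+r^2|\nabla^2w|\le Cw$.

\subsection{Configuration space and semigroup}
We set $\Omega_L:=\N^{\T_L}$ and identify its elements with their periodic extensions. We write $P^L_t$ for the semigroup on $\Omega_L$ when it must be distinguished from the one on $\Z^d$. By \eqref{e.small} and \eqref{e.grad}, we have $\frac12\eta(x)\le c_{x,e}(\eta)\le\frac32\eta(x)$ and, for every $y:\T_L\to\R$,
\begin{equation}\label{e.sbp}
\sum_{x,e}c_{x,e}(\eta)\big(y(x+e)-y(x)\big)=\sum_xh(\tau_x\eta):\nabla^2y(x).
\end{equation}

We attach to each pair $(x,e)$ an independent Poisson process of unit intensity on $[0,\infty)^2$. A point $(t,v)$ triggers the jump from $x$ to $x+e$ if $v<c_{x,e}(\eta_{t-})$. Since the rates are Lipschitz, two systems driven by the same clocks satisfy
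\begin{equation}\label{e.couple}
q_t(x)\le q_0(x)+C\int_0^t\sum_{|z-x|\le R+1}q_s(z)\,\d s,\qquad q_t(x):=\E|\eta_t(x)-\eta'_t(x)|.
\end{equation}
Hence $q_t(x)\le e^{Ct}\sum_ze^{-|x-z|}q_0(z)$. As in \cite{And}, this defines the process on $\Z^d$ from any configuration with $\sum_ze^{-|z|}\eta(z)<\infty$, as a limit of finite systems. The configuration $\eta_t$ is a translation-covariant function of $\eta_0$ and of the i.i.d.\ clocks. In particular, if a law $\mu$ of finite density is ergodic, then so is $\mu P_t$.

\begin{lemma}[Locality]\label{l.local}
Let $V$ be local and Lipschitz. On $\Z^d$ and on $\T_L$,
\begin{equation}\label{e.loc1}
|P_tV(\eta)-P_tV(\eta')|\le C_Ve^{Ct}\sum_ze^{-|z|}|\eta(z)-\eta'(z)|.
\end{equation}
If $\eta\in\Omega_L$ has $n$ particles, then
\begin{equation}\label{e.loc2}
|P^L_tV(\eta)-P_tV(\eta)|\le C_V\,n\,e^{Ct-L/4}.
\end{equation}
\end{lemma}
\begin{proof}
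The first bound follows from the estimate on $q_t$. For the second one, we give the two systems the same clocks in a fundamental domain centered at the origin. Then \eqref{e.couple} holds for $|x|\le L/3$, with $q_0=0$. At the other sites, comparison with the empty configuration gives $q_t(x)\le Ce^{Ct}n$. We conclude by applying Gronwall's lemma to $\sum_xe^{-|x|}q_t(x)$.
\end{proof}

Emptying the sites outside a large ball approximates any Lipschitz function $W$ by local ones. The error is small in $L^2(\mu)$, uniformly over translation-invariant laws $\mu$ with bounded second moments. We will often use the following consequence: if translation-invariant laws $\mu_j$ with $\sup_j\mu_j(\eta(0)^p)<\infty$ converge weakly to $\mu$, then
\begin{equation}\label{e.weak}
\mu_j(W)\to\mu(W)\quad\text{and}\quad\mu_j(W^2)\to\mu(W^2)\qquad\text{for every Lipschitz }W.
\end{equation}

\subsection{Moment bounds}
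For a function $V$, we denote by $V[\eta]$ the field $(t,x)\mapsto V(\tau_x\eta_t)$. By \eqref{e.sbp} and Duhamel's formula, the process on $\T_L$ satisfies
\begin{equation}\label{e.duh}
\eta_t=e^{t\Delta}\eta_0+(\cT\tilde h[\eta])_t+M_t.
\end{equation}
Here $M_t(z):=\sum_{x,e}\int_0^t\big(\mathsf k_{t-s}(z-x-e)-\mathsf k_{t-s}(z-x)\big)\,\d\tilde N_{x,e}(s)$, and $\tilde N_{x,e}$ is the compensated number of jumps from $x$ to $x+e$.

\begin{lemma}\label{l.mom}
For every $\eta_0\in\Omega_L$, $T>0$ and $n\in\N$,
\[
\frac1{TL^d}\,\E\int_0^T\|\eta_t\|_p^p\,\d t\le C\big(1+L^{-d}\|\eta_0\|_p^p\big),\qquad\nu_{L,n}(\eta(0)^p)\le C(1+nL^{-d})^p.
\]
\end{lemma}
\begin{proof}
Let $m^p$ be the first quantity, and let $m_0^p$ be the same with $e^{t\Delta}\eta_0$ in place of $\eta_t$. The variable $M_t(z)$ is the terminal value of a martingale with jumps bounded by $1$. Its predictable bracket $\Lambda_t(z)$ is at most the space-time convolution of $\frac32\eta$ with the kernel $\sum_e|\mathsf k_s(\cdot-e)-\mathsf k_s|^2$, whose total mass is at most $1$. The Burkholder--Rosenthal inequality gives $\E|M_t(z)|^p\le C(1+\E[\Lambda_t(z)^{p/2}])$. We also have $\|\tilde h[\eta]_t\|_p\le C\ep\|\eta_t\|_p$. By \eqref{e.duh}, \eqref{e.cz} and Young's inequality,
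\[
m\le m_0+C\ep m+C(1+m^{1/2}).
\]
Thus $m\le C(1+m_0)$ for small $\ep_0$, which gives the first bound. As $T\to\infty$, we have $m_0\to nL^{-d}$ and $m^p\to\nu_{L,n}(\eta(0)^p)$, where $n$ is the number of particles. Here we used that $\nu_{L,n}$ is translation invariant, by uniqueness.
\end{proof}

\section{Energy estimate for the linearized dynamics}\label{s.energy}

In this section, everything takes place on $\T_L$. A \emph{field} is a function $g(z,\eta)$ on $\T_L\times\Omega_L$. The operators $\nabla$, $\Delta$ and the norms act on $z$, while $\cL$, $P_t$ and $\pi_{x,e}$ act on $\eta$. For a function $U$ on $\Omega_L$, we write $DU$ for the field $D_zU(\eta)$. We set
\[
\cQ(g):=\sum_{x,e}c_{x,e}\|\pi_{x,e}g\|^2,\qquad\text{so that}\qquad\cL\|g\|^2=2\langle g,\cL g\rangle+\cQ(g).
\]

\subsection{The commutation relation}

\begin{lemma}\label{l.comm}
For every function $U$ on $\Omega_L$, we have $D\cL U=(\cL+\Delta+\cB)DU$, where
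\[
\cB g(z):=\sum_xD_z(\tilde h\circ\tau_x):\nabla^2g(x)+\sum_{x\ne z}\sum_e(D_zc_{x,e})\,\pi_{x,e}\big(g(z)-g(x)\big).
\]
Moreover, every field $g$ satisfies, at every configuration,
\begin{equation}\label{e.B}
\|\cB g\|^2\le C\ep^2\big(\|\Delta g\|^2+\cQ(\nabla g)\big).
\end{equation}
\end{lemma}
\begin{proof}
Let $g=DU$. The product rule gives
\begin{equation}\label{e.prod}
D_z\cL U(\eta)=\cL g(z,\eta)+\sum_{x,e}D_zc_{x,e}(\eta)\,(\pi_{x,e}U)(\eta+\delta_z).
\end{equation}
If $\eta(x)\ge1$, then $(\pi_{x,e}U)(\eta+\delta_z)=\pi_{x,e}U(\eta)+\pi_{x,e}g(z,\eta)$. For $z=x$, the left side equals $g(x+e,\eta)-g(x,\eta)$. Therefore, when $\eta(x)\ge1$,
\begin{equation}\label{e.jump}
\pi_{x,e}U=g(x+e)-g(x)-\pi_{x,e}g(x),
\end{equation}
and for every $z$,
\begin{equation}\label{e.key}
(\pi_{x,e}U)(\eta+\delta_z)=g(x+e)-g(x)+\pi_{x,e}\big(g(z)-g(x)\big),
\end{equation}
with the right sides evaluated at $\eta$. If $\eta(x)=0$, then $D_zc_{x,e}(\eta)=0$ unless $z=x$, and in that case \eqref{e.key} is still true. We insert \eqref{e.key} into \eqref{e.prod}. We then subtract the identities \eqref{e.sbp} at $\eta+\delta_z$ and at $\eta$, both with $y=g(\cdot,\eta)$. This yields the commutation relation.

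In the second sum defining $\cB g(z)$, the coefficient $D_zc_{x,e}$ is bounded by $\ep$. It vanishes unless $|x-z|\le R$ and $\eta(x)\ge1$, in which case $c_{x,e}\ge\frac12$. Writing $g(z)-g(x)$ as a sum of gradients along a path, we get
\begin{equation}\label{e.Bpt}
|\cB g(z)|^2\le C\ep^2\sum_{|x-z|\le R}\Big(|\nabla^2g(x)|^2+\sum_ec_{x,e}\sum_{|x'-z|\le R}|\pi_{x,e}\nabla g(x')|^2\Big).
\end{equation}
Summing over $z$ and using \eqref{e.planch} gives \eqref{e.B}.
\end{proof}

Let $r\ge1$, and let $w$ be either $w_r$ or the constant $1$. For a field $g$, and with $v:=wg$, we define two functions of the configuration,
\begin{align*}
\cN(g)&:=\|v\|^2+r^2\|\nabla v\|^2,\\
\cE(g)&:=r^{-2}\cN(g)+r^2\|\Delta v\|^2+\cQ(v)+r^2\cQ(\nabla v).
\end{align*}
We write $\cN_r$ and $\cE_r$ when $w=w_r$. Multiplying \eqref{e.Bpt} by $w(z)^2$ and applying the product rule to $g=v/w$, we find
\begin{equation}\label{e.Bw}
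r^2\|w\cB g\|^2\le C\ep^2\cE(g).
\end{equation}

\begin{proposition}[Energy estimate]\label{p.energy}
Let $\iota\in\{0,1\}$, and suppose that the time-dependent fields $g$ and $G$ satisfy $(\partial_t+\cL+\Delta+\iota\cB)g=-G$ on $[0,T]$. For every initial configuration $\eta$,
\begin{multline}\label{e.energy}
\cN(g_0)(\eta)+\E_\eta\int_0^T\cE(g_t)(\eta_t)\,\d t\\
\le Ce^{CT/r^2}\,\E_\eta\Big[\cN(g_T)(\eta_T)+r^2\int_0^T\|wG_t(\cdot,\eta_t)\|^2\,\d t\Big].
\end{multline}
\end{proposition}
\begin{proof}
The field $v=wg$ solves $(\partial_t+\cL)v=-\Delta v-J$, where
\[
J:=wG+\iota w\cB g+\big(w\Delta g-\Delta(wg)\big).
\]
By \eqref{e.Bw} and the bounds on the derivatives of $1/w$,
\[
r^2\|J\|^2\le Cr^2\|wG\|^2+C\ep^2\cE(g)+Cr^{-2}\cN(g).
\]
Using that $\langle v,-\Delta v\rangle\ge0$, we obtain, for small $\ep_0$,
\begin{align*}
(\partial_t+\cL)\cN(g)&=2\langle v-r^2\Delta v,-\Delta v-J\rangle+\cQ(v)+r^2\cQ(\nabla v)\\
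&\ge r^2\|\Delta v\|^2+\cQ(v)+r^2\cQ(\nabla v)-r^{-2}\|v\|^2-2r^2\|J\|^2\\
&\ge\tfrac12\cE(g)-C_1r^{-2}\cN(g)-C_1r^2\|wG\|^2.
\end{align*}
Dynkin's formula for $e^{C_1t/r^2}\cN(g_t)(\eta_t)$ gives \eqref{e.energy}. It applies because the process visits finitely many configurations.
\end{proof}

By Lemma~\ref{l.comm}, the proposition applies with $\iota=1$, $g=DU$ and $G=DF$ whenever $(\partial_t+\cL)U=-F$. We record two cases with $w=1$. Let $F$ be any function on $\Omega_L$, $S\ge1$ and $\chi\in L^2([0,S])$, and set $U:=\frac1S\int_0^S\chi(t)P_tF\,\d t$. The choice $r^2=T=S$ gives
\begin{equation}\label{e.ces}
\|DU\|^2+S\|\nabla DU\|^2\le\frac CS\int_0^S\chi(t)^2P_t\big(\|DF\|^2\big)\,\d t.
\end{equation}
With no source term and $r^2=1+t$, we get
\begin{equation}\label{e.growth}
\|DP_tF\|^2\le C(1+t)P_t\big(\|DF\|^2\big).
\end{equation}

\subsection{Variance of additive functionals}
By \eqref{e.jump}, for $g=DU$ we have
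\begin{equation}\label{e.cdc}
\sum_{x,e}c_{x,e}(\pi_{x,e}U)^2\le2\cQ(g)+3\sum_{x,e}\eta(x)\big(g(x+e)-g(x)\big)^2.
\end{equation}
To handle the unbounded factor $\eta(x)$, we set $m_r(\eta):=r^{-d/p}\|w_r^{-2}\eta\|_p$. For $1\le r\le L$, H\"older's inequality and \eqref{e.gn} give
\begin{equation}\label{e.holder}
\sum_xw_r(x)^{-2}\eta(x)y(x)^2\le Cm_r(\eta)\,\|y\|\,\big(\|y\|+r\|\nabla y\|\big).
\end{equation}
By Lemma~\ref{l.mom}, $\nu_{L,n}(m_r^2)\le C(1+nL^{-d})^2$. For a random variable $Z$, we write
\[
\Var_0(Z):=\E\big[(Z-\E[Z\,|\,\eta_0])^2\big].
\]

\begin{proposition}\label{p.var}
Let $1\le r\le L$, $\kappa\ge1$ and $T\le\kappa r^2$. Consider an initial law with a fixed number of particles such that $\E\int_0^Tm_r(\eta_t)^2\,\d t\le\kappa r^2$. Given $Z=H(\eta_T)+\int_0^TF_t(\eta_t)\,\d t$, set
\begin{align*}
A&:=\E\Big[\cN_r(DH)(\eta_T)+r^2\int_0^T\|w_rDF_t(\eta_t)\|^2\,\d t\Big],\\
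A_\infty&:=\sup_{\Omega_L}\cN_r(DH)+r^2\int_0^T\sup_{\Omega_L}\|w_rDF_t\|^2\,\d t.
\end{align*}
Then $\Var_0(Z)\le C_\kappa\sqrt{AA_\infty}\le C_\kappa A_\infty$.
\end{proposition}
\begin{proof}
Let $U$ solve $(\partial_t+\cL)U=-F$ with $U_T=H$, and set $g=DU$ and $v=w_rg$. The variable $Z-U_0(\eta_0)$ is the terminal value of the Dynkin martingale of $U$. Hence $\Var_0(Z)$ is the expected time integral of the left side of \eqref{e.cdc}. Proposition~\ref{p.energy}, applied on each interval $[t,T]$, gives
\[
\sup_{t\le T}\sup_{\Omega_L}\cN_r(g_t)\le C_\kappa A_\infty,\qquad\E\int_0^T\cE_r(g_t)(\eta_t)\,\d t\le C_\kappa A.
\]
Since $w_r\ge1$, we have $\cQ(g)\le\cE_r(g)$, so this term contributes at most $C_\kappa A$. For the other term, we note that
\[
w_r(x)|g(x+e)-g(x)|\le C|v(x+e)-v(x)|+Cr^{-1}|v(x)|,
\]
and use \eqref{e.holder} with $y=v(\cdot+e)-v$ and with $y=v/r$. This gives
\[
\sum_{x,e}\eta(x)\big(g(x+e)-g(x)\big)^2\le Cr^{-1}m_r(\eta)\,\cN_r(g)^{1/2}\,\cE_r(g)^{1/2}.
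\]
The Cauchy--Schwarz inequality completes the proof.
\end{proof}

\subsection{Relaxation}

\begin{proposition}\label{p.relax}
Let $n\le\kappa L^d$ and $1\le r\le L$. For every function $F$ on $\Omega_L$ and $t\in[0,L^2]$,
\[
\Var_{\nu_{L,n}}(P_tF)\le C_\kappa\,(1+t/r^2)^{-\beta}\sup_{\Omega_L}\cN_r(DF).
\]
\end{proposition}
\begin{proof}
We write $\nu:=\nu_{L,n}$.

\smallskip
\textit{Step 1: contraction between consecutive scales.} We show that there is $K(d,R,\beta)\ge2$ such that, if $\bar r:=Kr\le L$ and $\cN_r(DF)\le1$ on $\Omega_L$, then
\begin{equation}\label{e.contr}
\cN_{\bar r}(DP_{\bar r^2}F)\le K^{-2\beta}\quad\text{on }\Omega_L.
\end{equation}
Let $T=\bar r^2$, $g_t:=DP_{T-t}F$ and $g^\circ_t:=P_{T-t}e^{(T-t)\Delta}DF$. Given $y$ with $\|w_ry\|\le1$, we split it as $y'+y''$, where $y':=y\mathbf 1_{\{|z|\le\bar r\}}$. Then $\|y'\|_1\le Cr^{d/2}$ and $\|w_{\bar r}y''\|\le CK^{-2d}$. By \eqref{e.hk} and Young's inequality,
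\[
\cN_{\bar r}(e^{T\Delta}y)^{1/2}\le C\bar r^{-d/2}\|y'\|_1+C\|w_{\bar r}y''\|\le CK^{-d/2}.
\]
By convexity, $\cN_{\bar r}(g^\circ_0)\le CK^{-d}$.

The difference $g-g^\circ$ vanishes at time $T$, and solves the equation of Proposition~\ref{p.energy} with $\iota=0$ and $G=\cB g$. We apply that proposition at scale $\bar r$, then use $w_{\bar r}\le w_r$ and \eqref{e.Bw}, and finally apply the proposition to $g$ at scale $r$:
\[
\cN_{\bar r}(g_0-g^\circ_0)(\eta)\le CK^2\ep^2\,\E_\eta\int_0^T\cE_r(g_t)(\eta_t)\,\d t\le CK^2e^{CK^2}\ep^2.
\]
Since $2\beta<d$, we get \eqref{e.contr} by choosing $K$ large and then $\ep_0$ small.

\smallskip
\textit{Step 2: the scale of the torus.} We show that if $\|DF\|^2+L^2\|\nabla DF\|^2\le1$ on $\Omega_L$, then $\Var_\nu(F)\le C_\kappa$. Let now $g_t:=DP_tF$ and $X_t:=\|\Delta g_t\|^2+\cQ(\nabla g_t)$. By Lemma~\ref{l.comm} and \eqref{e.planch},
\[
(\cL-\partial_t)\|\nabla g\|^2=2\|\Delta g\|^2+2\langle\Delta g,\cB g\rangle+\cQ(\nabla g)\ge\tfrac12X\ge8L^{-2}\|\nabla g\|^2.
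\]
Hence $\|\nabla g_t\|\le L^{-1}e^{-4t/L^2}$ on $\Omega_L$, and $\int_t^\infty\nu(X_s)\,\d s\le2L^{-2}e^{-8t/L^2}$. The Cauchy--Schwarz inequality on intervals of length $L^2$ then gives $\int_0^\infty\nu(X_s)^{1/2}\,\d s\le C$. Next,
\[
\partial_t\,\nu(\|g\|^2)+\nu(\cQ(g))\le2\nu(\langle g,\cB g\rangle)\le2\nu(\|g\|^2)^{1/2}\nu(X)^{1/2}.
\]
Thus $\nu(\|g_t\|^2)\le C$ for all $t$, and $\int_0^\infty\nu(\cQ(g_t))\,\d t\le C$. By \eqref{e.cdc}, \eqref{e.holder} with $r=L$, and \eqref{e.planch},
\[
\Var_\nu(F)=\int_0^\infty\nu\Big(\sum_{x,e}c_{x,e}(\pi_{x,e}P_tF)^2\Big)\d t\le C+C\int_0^\infty\nu\big(m_LX_t^{1/2}\big)\,\d t\le C_\kappa.
\]

\smallskip
\textit{Step 3: summation over the scales.} We normalize $\sup\cN_r(DF)=1$. Let $r_j:=K^jr$, and let $j_*$ be the largest $j$ with $r_j\le L$. We set $t_j:=r_1^2+\dots+r_j^2$ and $F_j:=P_{t_j}F$. By Step 1, $\cN_{r_j}(DF_j)\le K^{-2\beta j}$ for $j\le j_*$. For $j<j_*$, Proposition~\ref{p.var} for the stationary process gives
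\[
\Var_\nu(F_j)-\Var_\nu(F_{j+1})=\Var_0\big(F_j(\eta_{r_{j+1}^2})\big)\le C_\kappa K^{-2\beta j}.
\]
Since $L\le Kr_{j_*}$, Step 2 gives $\Var_\nu(F_{j_*})\le C_\kappa K^{-2\beta j_*}$. Hence $\Var_\nu(F_j)\le C_\kappa(r_j/r)^{-2\beta}$ for every $j\le j_*$. For $t\le L^2$, the largest $j\le j_*$ with $t_j\le t$ satisfies $t\le Cr_j^2$. The result follows, since $\Var_\nu(P_tF)$ decreases with $t$.
\end{proof}

\section{Stationary states and hydrodynamic limit}\label{s.hydro}

\subsection{Loss of microscopic information}
A function satisfying \eqref{e.ces} with $S$ large only sees the coarse-grained density, in the following sense.

\begin{lemma}\label{l.thin}
Suppose that $\|DU\|^2+S\|\nabla DU\|^2\le1$ on $\Omega_L$. For every $\eta,\eta'\in\Omega_L$ and $1\le\ell<L/2$,
\[
|U(\eta')-U(\eta)|\le\|(\eta'-\eta)^\ell\|+C\big(\ell^{-d/2}+\ell S^{-1/2}\big)\big(\|\eta\|+\|\eta'\|\big).
\]
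\end{lemma}
\begin{proof}
For $s\in(0,1)$, we delete each particle of $\eta$ with probability $s$ and each particle of $\eta'$ with probability $1-s$, all independently. Let $\zeta$ be the configuration of all remaining particles, and let $\omega(z)$ and $\omega'(z)$ be the numbers of particles of $\eta$ and $\eta'$ deleted at $z$.

The mean $\E[U(\zeta)]$ is affine in the probability of keeping a given particle. If this particle sits at $z$, the slope is the conditional mean of $D_zU(\zeta)$ given that the particle is deleted. Therefore
\[
\frac{\d}{\d s}\E[U(\zeta)]=\E\langle DU(\zeta),\xi\rangle,\qquad\xi:=\frac{\omega'}{1-s}-\frac\omega s.
\]
The hypothesis gives $|\langle DU,\xi\rangle|\le\|\xi^\ell\|+C\ell S^{-1/2}\|\xi\|$. The field $\tilde\xi:=\xi-(\eta'-\eta)$ has independent centered entries, with variances at most $(\eta(z)+\eta'(z))/(s(1-s))$. Since $\eta\le\eta^2$,
\[
\E\|\tilde\xi\|^2\le\frac{\|\eta\|^2+\|\eta'\|^2}{s(1-s)},\qquad\E\|\tilde\xi^\ell\|^2=(2\ell+1)^{-d}\,\E\|\tilde\xi\|^2.
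\]
We conclude by integrating over $s$, as $(s(1-s))^{-1/2}$ is integrable.
\end{proof}

Let $\cR\subseteq[0,\infty)$ be the set of densities of the ergodic elements of $\cS$. It contains $0$.

\begin{proposition}\label{p.class}
For each $\rho\in\cR$, there is only one ergodic $\nu_\rho\in\cS$ of density $\rho$. Every element of $\cS$ is a mixture of $(\nu_\rho)_{\rho\in\cR}$. For every Lipschitz $V$ and $\rho,\rho'\in\cR$,
\begin{equation}\label{e.lip}
|\nu_\rho(V)-\nu_{\rho'}(V)|\le C\Lip(V)|\rho-\rho'|.
\end{equation}
\end{proposition}
\begin{proof}
\textit{Step 1: comparison of two ergodic laws.} Let $\mu,\mu'$ be ergodic laws with finite second moments and densities $\rho,\rho'$, and let $V$ be local and Lipschitz. We claim that
\begin{equation}\label{e.compare}
\limsup_{S\to\infty}\Big(\frac1S\int_0^S|\mu(P_tV)-\mu'(P_tV)|^2\,\d t\Big)^{1/2}\le C\Lip(V)|\rho-\rho'|.
\end{equation}
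Let $F:=\sum_{x\in\T_L}V\circ\tau_x$, so that $\|DF\|^2\le\Lip(V)^2L^d$. We fix $\chi$ with $\frac1S\int_0^S\chi^2\le1$ and define $U$ as in \eqref{e.ces}. We apply Lemma~\ref{l.thin} to the restrictions to a box of side $L$ of independent samples $\eta$ and $\eta'$ of $\mu$ and $\mu'$. We then divide by $L^d$ and take expectations.

By Lemma~\ref{l.local}, $L^{-d}\E[P^L_tF(\eta)]$ converges to $\mu(P_tV)$ as $L\to\infty$, uniformly for $t\le S$. In the limit, $\frac1S\int_0^S\chi(t)(\mu(P_tV)-\mu'(P_tV))\,\d t$ is thus at most
\[
C\Lip(V)\Big(\E\big[(\eta^\ell(0)-\eta'^\ell(0))^2\big]^{1/2}+C_{\mu,\mu'}\big(\ell^{-d/2}+\ell S^{-1/2}\big)\Big).
\]
We optimize over $\chi$, let $S\to\infty$, and then let $\ell\to\infty$ using the ergodic theorem. This proves \eqref{e.compare}. For stationary $\mu$ and $\mu'$, it gives uniqueness, and also \eqref{e.lip}, first for local $V$ and then in general by approximation.

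\smallskip
\textit{Step 2: ergodic decomposition.} Let $\nu\in\cS$ have ergodic decomposition $\int\mu\,\mathfrak m(\d\mu)$. Almost every component $\mu$ has a finite second moment. The law $\mu P_t$ is ergodic, and it has the same density as $\mu$, by the convergence in Step 1 with $V=\eta(0)$. By uniqueness of the decomposition, $\mathfrak m$ is invariant under $\mu\mapsto\mu P_t$. The same is then true of its conditional law $\mathfrak m_\rho$ given the density, for almost every $\rho$ and Lebesgue-almost every $t$. For bounded local $V$, it follows that
\[
\iint|\mu(V)-\mu'(V)|^2\,\d\mathfrak m_\rho\,\d\mathfrak m_\rho=\iint\frac1S\int_0^S|\mu(P_tV)-\mu'(P_tV)|^2\,\d t\,\d\mathfrak m_\rho\,\d\mathfrak m_\rho.
\]
By \eqref{e.compare} and dominated convergence, the right side tends to $0$ as $S\to\infty$. Hence $\mathfrak m_\rho$ is concentrated on a single ergodic law. This law is invariant under $P_t$ for almost every $t$, and thus for every $t$ by the semigroup property.
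\end{proof}

For now, we extend $\Phi_V:\rho\mapsto\nu_\rho(V)$ from $\cR$ to $\R$ without increasing its Lipschitz constant. We set $\tilde\Phi:=\Phi_{\tilde h}$, entry by entry. By \eqref{e.lip} and \eqref{e.small}, we can choose $\ep_0$ so that
\begin{equation}\label{e.half}
|\tilde\Phi(\rho)-\tilde\Phi(\rho')|\le\tfrac12|\rho-\rho'|.
\end{equation}
Let $\cT_\infty$ be the analogue of $\cT$ on the continuous torus; it has norm at most $1$ on $L^2([0,T]\times\T)$. By the contraction principle, the equation
\begin{equation}\label{e.mild}
u=e^{t\Delta_\T}u_0+\cT_\infty\tilde\Phi(u)
\end{equation}
has a unique solution in this space, for every $T$ and every $u_0\in L^2(\T)$. Testing against Fourier modes shows that \eqref{e.mild} is equivalent to \eqref{e.pde} with $\Phi_h(\rho)=\rho\,\id+\tilde\Phi(\rho)$.

\subsection{Local stationarity}
We will treat two regimes together, both with $N\to\infty$.
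\begin{itemize}
\item[(I)] The process on $\T_L$ starts from $\nu_{L,n}$, with $L/N\to\infty$ and $nL^{-d}\to\rho$. We set $\M:=\R^d$ and $u:=\rho$, and identify $\T_L$ with a box centered at the origin.
\item[(II)] We have $L=N$, and $\eta_0$ is as in Theorem~\ref{t.noneq}. We set $\M:=\T$, and $u$ is the solution of \eqref{e.mild}.
\end{itemize}
A function on $\T_L$ is viewed as a function on $\M$ that is constant on cells of side $1/N$.

\begin{proposition}\label{p.le}
We have $\cR=[0,\infty)$, and $\nu_{L,n}$ converges weakly to $\nu_\rho$ whenever $L\to\infty$ and $nL^{-d}\to\rho$. Moreover, consider regime (I) or (II). Let $W$ be Lipschitz, and let $\psi^N$ be functions on $[0,T]\times\T_L$ that converge to $\psi$ in $L^2([0,T]\times\M)$, with supports in a fixed compact set. Then, in $L^1$ of the probability space,
\begin{equation}\label{e.le}
N^{-d}\int_0^T\sum_x\psi^N(s,x)\,W(\tau_x\eta_{N^2s})\,\d s\longrightarrow\int_0^T\!\!\int_\M\psi\,\Phi_W(u).
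\end{equation}
\end{proposition}
\begin{proof}
We consider either the process started from $\nu_{L,n}$ with $nL^{-d}\to\rho$, up to time $T_L:=L^3$, or the process of regime (II), up to time $T_L:=TL^2$. We use the norm
\[
\tn{y}^2:=\frac1{T_LL^d}\,\E\int_0^{T_L}\|y_t\|^2\,\d t.
\]

\smallskip
\textit{Step 1: one-block estimate.} Let $\mu_L$ be the law of $\tau_x\eta_t$ for uniformly chosen $(t,x)\in[0,T_L]\times\T_L$. By Lemma~\ref{l.mom}, these laws have bounded $p$-th moments. It suffices to argue along a subsequence on which they converge, say to $\nu$.

For bounded local $V$, we have $|\mu_L(P^L_sV)-\mu_L(V)|\le2s\sup|V|/T_L$. By Lemma~\ref{l.local} and \eqref{e.weak}, it follows that $\nu\in\cS$. Proposition~\ref{p.class}, the $L^2$ ergodic theorem under $\nu$, and \eqref{e.weak} then give, for every Lipschitz $W$,
\begin{equation}\label{e.one}
\lim_{\ell\to\infty}\lim_{L\to\infty}\tn{W[\eta]^\ell-\Phi_W(\eta^\ell)}=0.
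\end{equation}

\smallskip
\textit{Step 2: consistency.} In the stationary case, we set $u^L:=\rho$. In regime (II), we let $u^L(t,x)$ be the average of $u(t/L^2,\cdot)$ over the cell of $x$. For each fixed $\ell$, we claim that
\begin{equation}\label{e.consist}
\tn{u^L-e^{t\Delta}\eta_0^\ell-\cT\tilde\Phi(u^L)}\to0.
\end{equation}
In the stationary case, this holds because $\cT$ annihilates constants and $T_L\gg L^2$.

In regime (II), we check that after rescaling, each term converges in $L^2([0,T]\times\T)$ to the corresponding term of \eqref{e.mild}. Each Fourier mode of $e^{t\Delta}\eta_0^\ell$ converges. The modes of macroscopic frequency above $k$ contribute $O(k^{-2})$ to the squared norm, since $L^{-d}\|\eta_0\|^2$ is bounded. The functions $u^L$ and $\tilde\Phi(u^L)$ converge to $u$ and $\tilde\Phi(u)$. Finally, $\cT$ converges to $\cT_\infty$ on trigonometric polynomials in space with coefficients in $L^2([0,T])$, and hence in general by \eqref{e.cz}.

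\smallskip
\textit{Step 3: stability.} If there are $n$ particles, then
\[
\E\|M_t^\ell\|^2\le Cn\int_0^\infty\|\nabla\mathsf k^\ell_s\|^2\,\d s\le Cn\|\mathsf k_0^\ell\|^2\le Cn\ell^{-d}.
\]
We average \eqref{e.duh} over blocks, and use \eqref{e.cz} with $q=2$, \eqref{e.half} and \eqref{e.consist}. As $L\to\infty$, this gives
\[
\tn{\eta^\ell-u^L}\le\tfrac12\tn{\eta^\ell-u^L}+\tn{\tilde h[\eta]^\ell-\tilde\Phi(\eta^\ell)}+C(nL^{-d})^{1/2}\ell^{-d/2}+o(1).
\]
Using \eqref{e.one}, first for $\tilde h$ and then for $W$, we conclude that
\begin{equation}\label{e.strong}
\lim_{\ell\to\infty}\limsup_{L\to\infty}\Big(\tn{\eta^\ell-u^L}+\tn{W[\eta]^\ell-\Phi_W(u^L)}\Big)=0.
\end{equation}

\smallskip
\textit{Step 4: conclusion.} In the stationary case, we have $\mu_L=\nu_{L,n}$, and \eqref{e.strong} says that $\eta^\ell(0)$ converges to $\rho$ in $L^2(\nu)$. By Proposition~\ref{p.class}, $\rho\in\cR$ and $\nu=\nu_\rho$. Since $\rho\ge0$ is arbitrary, the first two assertions follow.

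By the Cauchy--Schwarz inequality and Lemma~\ref{l.mom}, it suffices to prove \eqref{e.le} when $\psi^N(s,x)=\psi(s,x/N)$ with $\psi$ smooth and compactly supported. We can then replace $W[\eta]$ by $W[\eta]^\ell$ with a vanishing error, and apply \eqref{e.strong}. In regime (I), we use here that the law of $W[\eta]^\ell(t,x)$ does not depend on $(t,x)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.noneq} (1)]
By \eqref{e.strong} and Lemma~\ref{l.mom}, the function $u$ is nonnegative and belongs to $L^p([0,T]\times\T)$. Its uniqueness was shown with \eqref{e.mild}. For smooth $f$, the martingale in Dynkin's formula for $N^{-d}\sum_xf(x/N)\eta_{N^2t}(x)$ has variance $O(N^{-d})$. By \eqref{e.sbp} and \eqref{e.le}, the other terms converge to $\int fu_0+\int_0^t\int\partial^2f:\Phi_h(u)$, which is the pairing of $f$ with $u(t,\cdot)$.
\end{proof}

\section{Homogenization of the linearized dynamics}\label{s.homog}

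We fix a local Lipschitz function $V$, and define on $\Z^d$ its total response to the addition of one particle,
\[
\gamma_t:=\sum_{x\in\Z^d}D_0P_t(V\circ\tau_x).
\]
By \eqref{e.loc1}, locally uniformly in $t$, the term of index $x$ is $O(e^{-|x|})$. Its Lipschitz coefficient at $z$ is thus $O(\min(e^{-|x|},e^{-|z-x|}))$. Hence $\gamma_t$ is bounded and Lipschitz, locally uniformly in $t$.

On the torus, we set $F:=\sum_{x\in\T_L}V\circ\tau_x$ and $\gamma^L_t:=D_0P^L_tF$, so that $D_zP^L_tF=\gamma^L_t\circ\tau_z$. Applying Lemma~\ref{l.local} term by term, we see that for every $\kappa$ and $S$,
\begin{equation}\label{e.gammaL}
\lim_{L\to\infty}\ \sup_{t\le S}\ \sup_{\eta\in\Omega_L,\ \|\eta\|_1\le\kappa L^d}|\gamma^L_t(\eta)-\gamma_t(\eta)|=0.
\end{equation}
For a compactly supported probability measure $\theta$ on $[0,\infty)$, we write $\Gamma_\theta:=\int\gamma_t\,\theta(\d t)$, and define $\Gamma^L_\theta$ likewise. We denote by $\lambda_S$ the uniform law on $[0,S]$, and set $\Gamma_S:=\Gamma_{\lambda_S}$.

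\begin{proposition}\label{p.homog}
The function $\Phi_V$ is continuously differentiable on $[0,\infty)$. For every $\rho\ge0$ and $S\ge1$, we have $\|\Gamma_S\|_{L^2(\nu_\rho)}\le C\Lip(V)$, and
\begin{equation}\label{e.homog}
\lim_{S\to\infty}\|\Gamma_S-\Phi_V'(\rho)\|_{L^2(\nu_\rho)}=0.
\end{equation}
Moreover, for every $a\in\R$,
\begin{equation}\label{e.deriv}
|\Phi'_V(\rho)-a|\le C\|\Gamma_S-a\|_{L^2(\nu_\rho)}.
\end{equation}
\end{proposition}
\begin{proof}
In this proof, $|\cdot|_\rho$ stands for the norm of $L^2(\nu_\rho)$.

\smallskip
\textit{Step 1: estimates in infinite volume.} Let $H:=\int P^L_tF\,\theta(\d t)-a\sum_x\eta(x)$. We apply \eqref{e.ces} with $\chi=1$ to $H$ and to $F$, and \eqref{e.growth} to $F$. We integrate against $\nu_{L,n}$, which is stationary and translation invariant, and divide by $L^d$. We then pass to the limit with Proposition~\ref{p.le}, \eqref{e.weak} and \eqref{e.gammaL}. Since the number of particles is conserved, the results are
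\begin{gather}
|\Gamma_{\lambda_S*\theta}-a|_\rho\le C|\Gamma_\theta-a|_\rho,\label{e.h1}\\
|\Gamma_S|_\rho+S^{1/2}\sum_i|\Gamma_S\circ\tau_{e_i}-\Gamma_S|_\rho\le C\Lip(V),\label{e.h2}\\
|\gamma_t|_\rho\le C(1+t)^{1/2}\Lip(V).\label{e.h3}
\end{gather}

\smallskip
\textit{Step 2: convergence to a constant.} By \eqref{e.h2}, $\Gamma_S$ has a weak limit point as $S\to\infty$, and this limit point is translation invariant. By ergodicity, it is a constant, which we call $a(\rho)$.

Let $\delta>0$. By Mazur's lemma, some finite convex combination $\theta$ of the measures $\lambda_S$ satisfies $|\Gamma_\theta-a(\rho)|_\rho\le\delta$. The measure $\lambda_S*\theta-\lambda_S$ has total variation at most $C_\theta/S$, and is supported in $[0,S+C_\theta]$. By \eqref{e.h1} and \eqref{e.h3},
\[
|\Gamma_S-a(\rho)|_\rho\le C\delta+C_{\theta,V}S^{-1/2}.
\]
Hence $\Gamma_S$ converges to $a(\rho)$ in $L^2(\nu_\rho)$.

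\smallskip
\textit{Step 3: identification of the constant.} We take $H$ as in Step 1, with $\theta=\lambda_S$ and any $a\in\R$. As $S'\to\infty$, the function $\frac1{S'}\int_0^{S'}P^L_tH\,\d t$ converges to $\nu_{L,n}(F)-an$ on configurations with $n$ particles. Thus \eqref{e.ces}, with $S'$ in place of $S$, yields in the limit
\[
|\nu_{L,n+1}(F)-\nu_{L,n}(F)-a|\le C\|\Gamma^L_S-a\|_{L^2(\nu_{L,n})}.
\]
We sum over $\rho_1L^d\le n<\rho_2L^d$, divide by $L^d$ and let $L\to\infty$. By dominated convergence,
\[
|\Phi_V(\rho_2)-\Phi_V(\rho_1)-a(\rho_2-\rho_1)|\le C\int_{\rho_1}^{\rho_2}|\Gamma_S-a|_{\rho'}\,\d\rho'.
\]
The integrand is continuous, by \eqref{e.lip} applied to $(\Gamma_S-a)^2$. We choose $a=a(\rho)$ and $S$ large. This shows that the difference quotient of $\Phi_V$ between $\rho_1$ and $\rho_2$ tends to $a(\rho)$ when both points tend to $\rho$. Hence $\Phi_V$ is continuously differentiable, with derivative $a(\cdot)$. For general $a$, the same inequality gives \eqref{e.deriv}.
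\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.states}]
In view of Propositions~\ref{p.class}, \ref{p.le} and \ref{p.homog}, only \eqref{e.relax} remains. The quantity $\cN_1(DV)$ is bounded uniformly in $L$. We apply Proposition~\ref{p.relax} with $r=1$, and let $L\to\infty$ using \eqref{e.loc2} and \eqref{e.weak}.
\end{proof}

The bound $|\ab(\rho)-\id|\le\frac12$ now follows from \eqref{e.half}. Together with the $L^2$ estimate for the heat equation and the contraction principle, it gives existence and uniqueness for \eqref{e.back}.

\section{Gaussian fluctuations and long-range correlations}\label{s.fluct}

We work in regime (I) or (II), and fix $t>0$. In this section, constants may also depend on $t$, on the test functions and on the moment bounds for the initial data. By Lemma~\ref{l.mom}, Proposition~\ref{p.var} applies with $r=N$ and $T=N^2t$, for some $\kappa$ independent of $N$. For a local Lipschitz $V$ and a function $\psi^N$ on $[0,t]\times\T_L$, we set
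\[
I(\psi^N,V):=N^{-\frac d2}\int_0^t\sum_x\psi^N(s,x)\,V(\tau_x\eta_{N^2s})\,\d s.
\]
Proposition~\ref{p.var} gives
\begin{equation}\label{e.crude}
\Var_0\big(I(\psi^N,V)\big)\le C_VN^{-d}\int_0^t\|w_N\psi^N(s,\cdot)\|^2\,\d s.
\end{equation}

\subsection{The Boltzmann--Gibbs principle}

\begin{proposition}\label{p.bg}
Let $\psi\in C_c^\infty([0,t]\times\M)$ and $\psi^N(s,x):=\psi(s,x/N)$. Let $a^N(s,x)$ be the average of $\Phi'_V(u(s,\cdot))$ over the cell of $x$. Then
\[
\lim_{N\to\infty}\Var_0\Big(I(\psi^N,V)-I\big(\psi^Na^N,\eta(0)\big)\Big)=0.
\]
\end{proposition}
\begin{proof}
We fix $S\ge1$, and set
\[
F_s:=\sum_x\psi^N(s,x)\,V\circ\tau_x,\qquad F^S_s:=\frac1S\int_0^SP^L_vF_s\,\d v.
\]

\textit{Step 1: replacement of $F$ by $F^S$.} The function $U_s:=\int_0^S(1-v/S)P^L_vF_s\,\d v$ satisfies $\cL U_s=F_s^S-F_s$. By Dynkin's formula,
\[
N^2\int_0^t(F^S_s-F_s)(\eta_{N^2s})\,\d s=U_t(\eta_{N^2t})-U_0(\eta_0)-\int_0^t(\partial_sU_s)(\eta_{N^2s})\,\d s-\mathcal M,
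\]
where $\mathcal M$ is the terminal value of a martingale. By \eqref{e.loc1}, $|D_zU_s|$ and $|D_z\partial_sU_s|$ are bounded by $C_{S,V}$ and decay exponentially outside a ball of radius $CN$, uniformly in $\eta$. Since $\pi_{x,e}U(\eta)=(D_{x+e}U-D_xU)(\eta-\delta_x)$, we get $\E[\mathcal M^2]\le C_{S,V}N^{d+2}$. Proposition~\ref{p.var} gives the same bound on $\Var_0$ of the other terms. Therefore
\[
\Var_0\Big(N^{-\frac d2}\int_0^t(F^S_s-F_s)(\eta_{N^2s})\,\d s\Big)\le C_{S,V}N^{-2}.
\]

\textit{Step 2: linearization of $F^S$.} Let $H_s:=F_s^S-\sum_x(\psi^Na^N)(s,x)\eta(x)$. We apply Proposition~\ref{p.var} to $N^{-d/2}\int_0^tH_s(\eta_{N^2s})\,\d s$, for which
\[
A=N^{-d}\,\E\int_0^t\|w_NDH_s(\eta_{N^2s})\|^2\,\d s,\qquad A_\infty=N^{-d}\int_0^t\sup_{\Omega_L}\|w_NDH_s\|^2\,\d s.
\]
By \eqref{e.loc1} and the smoothness of $\psi$,
\begin{equation}\label{e.freeze}
\sum_zw_N(z)^2\,\big|D_zF^S_s-\psi^N(s,z)\,\Gamma^L_S\circ\tau_z\big|^2\le C_{S,V}N^{d-2}\quad\text{on }\Omega_L.
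\end{equation}
The weight $w_N$ is bounded on the support of $\psi^N$, the function $a^N$ is bounded, and $\|DF^S_s\|^2\le C_VN^d$ by \eqref{e.ces}. Using \eqref{e.freeze} outside that support, we get $\limsup_NA_\infty\le C_V$, with a constant that does not depend on $S$.

To estimate $A$, we use \eqref{e.freeze} and \eqref{e.gammaL}, expand the square, and apply \eqref{e.le} to the Lipschitz functions $\Gamma_S$ and $\Gamma_S^2$. This yields
\[
\limsup_{N\to\infty}A\le C\int_0^t\!\!\int_\M\psi(s,x)^2\,\big\|\Gamma_S-\Phi'_V(u(s,x))\big\|^2_{L^2(\nu_{u(s,x)})}\,\d x\,\d s.
\]
By Proposition~\ref{p.homog} and dominated convergence, the right side tends to $0$ as $S\to\infty$. Hence so does $\limsup_N\sqrt{AA_\infty}$. Together with Step 1, this proves the claim.
\end{proof}

\subsection{Central limit theorems}
In regime (I), $\varphi^{t,f}$ denotes the solution of \eqref{e.back} on $\R^d$. Its Fourier transform at time $s$ is $e^{-(t-s)k\cdot\ab(\rho)k}\hat f(k)$.

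\begin{proposition}\label{p.clt}
In regimes (I) and (II), the field $\tilde Y^N_t(f):=Y^N_t(f)-\E[Y^N_t(f)\,|\,\eta_0]$ converges to the centered Gaussian field with covariance \eqref{e.cov}, the spatial integral being over $\M$.
\end{proposition}
\begin{proof}
\textit{Step 1: martingale approximation.} Let $\psi\in C^\infty_c([0,t]\times\M)$ satisfy $\psi(t,\cdot)=f$, and let $\mathcal M^N_s(\psi)$ be the Dynkin martingale of $N^{-d/2}\sum_x\psi^N(s,x)\eta_{N^2s}(x)$. By \eqref{e.sbp}, the difference $Y^N_t(f)-\mathcal M^N_t(\psi)$ equals a function of $\eta_0$ plus
\[
I(\partial_s\psi^N,\eta(0))+\sum_{i,j}I(N^2\nabla^2_{ij}\psi^N,h_{ij}).
\]
By \eqref{e.crude}, we may replace $N^2\nabla^2\psi^N$ by $(\partial^2\psi)^N$. We then apply Proposition~\ref{p.bg} to each $h_{ij}$, and \eqref{e.crude} to the resulting linear functional. This gives
\begin{equation}\label{e.approx}
\limsup_{N\to\infty}\E\big[(\tilde Y^N_t(f)-\mathcal M^N_t(\psi))^2\big]\le C\int_0^t\!\!\int_\M(1+|x|)^{4d}\,\big|\partial_s\psi+\ab(u):\partial^2\psi\big|^2,
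\end{equation}
where $C$ does not depend on $\psi$.

\smallskip
\textit{Step 2: convergence of the martingales.} The jumps of $\mathcal M^N(\psi)$ are $O(N^{-1-d/2})$. Its predictable bracket at time $t'\le t$ is
\[
N^{2-d}\int_0^{t'}\sum_{x,e}c_{x,e}(\eta_{N^2s})\big(\psi^N(s,x+e)-\psi^N(s,x)\big)^2\,\d s,
\]
which converges in $L^1$ to $2\int_0^{t'}\int_\M\partial\psi\cdot\bs(u)\partial\psi$, by \eqref{e.le}. The same argument applies to the joint brackets of finitely many such martingales, each stopped at its own terminal time. Martingales with uniformly vanishing jumps, whose brackets converge to continuous deterministic limits, converge in law to the Gaussian martingale with these brackets \cite[Theorem~7.1.4]{EK}. The covariances converge too, since the brackets converge in $L^1$.

\smallskip
\textit{Step 3: choice of $\psi$.} We let $\psi$ approach $\varphi=\varphi^{t,f}$, keeping the terminal value $f$. In regime (I), we multiply $\varphi$ by smooth cutoff functions and use its rapid decay. In regime (II), we use smooth approximations in $L^2([0,t];H^2)\cap H^1([0,t];L^2)$, a space that embeds in $C([0,t];H^1)$. In both cases, the right side of \eqref{e.approx} tends to $0$.

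The limiting brackets converge to \eqref{e.cov}. This is clear in regime (I). In regime (II), it follows from $|\bs(u)|\le Cu$, from $u\in L^p$, and from the continuous version of \eqref{e.gn}, which give
\[
\int_0^t\!\!\int_\T u\,|\partial(\varphi-\psi)|^2\le C\int_0^t\|u\|_{L^p}\|\varphi-\psi\|_{H^1}\|\varphi-\psi\|_{H^2}\longrightarrow0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.noneq} (2)]
In regime (II), $\eta_0$ is deterministic, so $\tilde Y^N=Y^N$, and Proposition~\ref{p.clt} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t.stat}]
We fix finitely many times and test functions. For fixed $N$, the corresponding vector $(Y^N_{t_j}(f_j))_j$ under $\nu_{L,n}$ converges in law to the one under $\nu_\rho$, as $L\to\infty$ and $nL^{-d}\to\rho$. This follows from Proposition~\ref{p.le} and the couplings in the proof of Lemma~\ref{l.local}. The covariances converge as well, by Lemma~\ref{l.mom} and stationarity. Taking $L$ large enough in terms of $N$, we see that it suffices to prove the theorem in regime (I).

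By stationarity, we may shift all times by $S\ge1$. The function $F:=N^{-d/2}\sum_xf(x/N)\eta(x)$ satisfies $\cN_N(DF)\le C_f$. Since $L/N\to\infty$, Proposition~\ref{p.relax} gives, for $N$ large,
\[
\E\big[(Y^N_{t+S}(f)-\tilde Y^N_{t+S}(f))^2\big]=\Var_{\nu_{L,n}}\big(P^L_{N^2(t+S)}F\big)\le C_{f,\rho}S^{-\beta}.
\]
By Proposition~\ref{p.clt} and Plancherel's identity, $\tilde Y^N_{\cdot+S}$ converges to a centered Gaussian field with covariance
\[
\int_{\R^d}\frac{k\cdot\bs k}{k\cdot\ab k}\Big(e^{-|t-s|\,k\cdot\ab k}-e^{-(t+s+2S)\,k\cdot\ab k}\Big)\hat f(k)\overline{\hat g(k)}\,\frac{\d k}{(2\pi)^d}.
\]
It remains to let $S\to\infty$.
\end{proof}

\subsection{Failure of the Einstein relation}

\begin{proof}[Proof of Corollary~\ref{c.long}]
(1). The symbol $k\cdot\bs k/k\cdot\ab k$ is homogeneous of degree $0$ and smooth away from the origin. Its inverse Fourier transform therefore coincides, away from the origin, with a homogeneous function of degree $-d$. If this function vanished, the symbol would be a bounded polynomial, hence a constant, which we have excluded. If the covariances under $\nu_\rho$ were absolutely summable, with sum $c$, then $\E[Y^N_0(f)Y^N_0(g)]$ would converge to $c\int fg$. By \eqref{e.cov.stat}, the symbol would again be constant.

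(2). We show the dependence on $\ep$ by a superscript. The product Poisson measure of density $\rho$ is ergodic and stationary for $\ep=0$, so it equals $\nu^0_\rho$. We claim that for every local Lipschitz $V$,
\begin{equation}\label{e.cont}
\lim_{\ep\to0}\Phi^\ep_V(\rho)=\Phi^0_V(\rho)\qquad\text{and}\qquad\lim_{\ep\to0}(\Phi^\ep_V)'(\rho)=(\Phi^0_V)'(\rho).
\end{equation}
We drive the systems with parameters $\ep$ and $0$ by the same clocks. This adds the term $C\ep\int_0^t\sum_{|z-x|\le1}\E[\eta_s(z)]\,\d s$ to the right side of \eqref{e.couple}, so that
\begin{equation}\label{e.pert}
|P^\ep_tV(\eta)-P^0_tV(\eta)|\le C_V\,\ep\,e^{Ct}\sum_ze^{-|z|}\eta(z).
\end{equation}
The moment bounds are uniform in $\ep$. By \eqref{e.pert} and \eqref{e.weak}, every limit point $\nu$ of $\nu_\rho^\ep$ thus belongs to $\cS^0$.

Proposition~\ref{p.relax} with $t=0$ bounds the variance of $Y^N_0(f)$ under $\nu^\ep_\rho$ uniformly in $N$ and $\ep$, and this bound passes to $\nu$. Hence the spatial density equals $\rho$ almost surely under $\nu$, and $\nu=\nu^0_\rho$ by Theorem~\ref{t.states}. This proves the first limit in \eqref{e.cont}.

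For the second one, we use \eqref{e.deriv} with $a=(\Phi^0_V)'(\rho)$. Applying \eqref{e.pert} term by term in the definition of $\gamma_t$, with \eqref{e.loc1} for the tail, we see that $\Gamma^\ep_S-\Gamma^0_S$ tends to $0$ in $L^2(\nu^\ep_\rho)$. Hence
\[
\limsup_{\ep\to0}|(\Phi^\ep_V)'(\rho)-a|\le C\|\Gamma^0_S-a\|_{L^2(\nu^0_\rho)},
\]
and the right side tends to $0$ as $S\to\infty$, by \eqref{e.homog}.

In the model \eqref{e.example}, both $\bs$ and $\ab$ are diagonal. By \eqref{e.cont},
\[
\frac{\bs_{ii}(\rho)}{\ab_{ii}(\rho)}=\frac{\rho+\ep\,\Phi^\ep_{b_i}(\rho)}{1+\ep\,(\Phi^\ep_{b_i})'(\rho)}=\rho+\ep\big(B_i(\rho)-\rho B_i'(\rho)\big)+o(\ep).
\]
Under the hypothesis of (2), this ratio depends on $i$ for all small $\ep>0$.
\end{proof}

\end{document}
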